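\documentclass[a4paper]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\eps{\varepsilon}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Smaller Approximate Voronoi Diagrams via Boundary Envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $(1+\eps)$-approximate nearest-neighbor queries among $n$ points of $\IR^D$, for fixed $D\ge3$. The best storage bound known for query time $O(\log(n/\eps))$ is $O(n\eps^{-D/2})$, due to Arya, da Fonseca, and Mount. We show that the exponent $D/2$ is not optimal in any of these dimensions. In $\IR^3$ we reduce the storage from $O(n\eps^{-3/2})$ to $O(n\eps^{-1/2}\log^3(1/\eps))$. In general we reduce the exponent to at most $D/2-\sqrt{D/2}+1$.

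Our structure covers space by convex cells of constant complexity, each served by one input point. We prove that such a cover can require exponent $1/2$ in $\IR^3$, and exponent greater than $D/2-\sqrt{D+1}$ in $\IR^D$. This determines the worst-case size in three dimensions up to logarithmic factors, and shows that the optimal exponent is $D/2-\Theta(\sqrt D)$.

The main geometric step adapts Park's boundary-envelope method for hyperbolic farthest-point coresets. Moving queries along the rays through their nearest sites shows that a smoothed nearest-site map sends most queries close to a hypersurface, which removes one dimension from the count of cells. A second count, by the shapes of the cells, gives the saving of order $\sqrt D$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $P\subset\IR^D$ be a set of $n$ points, called \emph{sites}, and write
\[
 d_P(q)=\min_{p\in P}|q-p|.
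\]
A site $p$ is an \emph{$\eps$-nearest neighbor} of $q$ if $|q-p|\le(1+\eps)d_P(q)$. In fixed dimension, such a site can be found in logarithmic time using storage linear in $n$. What remains open is how that storage must depend on $\eps$.

The standard approach divides space into simple cells and stores one answer for each cell. Har-Peled~\cite{HP01} introduced these approximate Voronoi diagrams. Arya and Malamatos~\cite{AM02} reduced their size to $O(n\eps^{-D})$, and Arya, Malamatos, and Mount~\cite{AMM09} reduced it to $O(n\eps^{-(D-1)}\log(1/\eps))$. This is nearly optimal for axis-parallel cells~\cite{AM02}. Using anisotropic cells, Arya, da Fonseca, and Mount~\cite{AFM17} obtained query time $O(\log(n/\eps))$ with storage $O(n\eps^{-D/2})$. To our knowledge, this exponent has not been improved since. It is the exponent for approximating an arbitrary convex function of $D$ variables, and the nearest-neighbor problem inherits it through the lifting map.

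We show that nearest neighbors are easier than arbitrary convex functions, for two reasons. First, the nearest site does not change as a query moves toward it. The problem is therefore governed by a $(D-1)$-dimensional boundary, and any one group of sites needs only about $\eps^{-(D-1)/2}$ cells. Second, a group can need nearly that many cells only if it is large, and there are few large groups.

\paragraph{Main result.}
An \emph{$\eps$-Voronoi cover} of $P$ is a finite family of closed convex polyhedra, called cells, whose union is $\IR^D$. Each cell has at most $4D$ facets and carries a site that is an $\eps$-nearest neighbor of all its points. Cells may overlap. The diagrams of~\cite{HP01,AM02} become covers when each of their cells is cut into a constant number of boxes. Put
\[
 \beta_D=\min\left\{\frac{D-1}{2}\Bigl(1-\frac1{\lceil D/2\rceil}\Bigr),\ \frac D2-\sqrt{\frac D2}+1\right\},
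 \qquad
 \gamma_D=\frac{D+1-m-k}{2},
\]
where $m=\lceil\sqrt{D+1}\,\rceil$ and $k=\lceil(D+1)/m\rceil-1$. Since $k\le m-1$, we have $\gamma_D>D/2-\sqrt{D+1}$.

\begin{theorem}\label{thm:main}
Fix $D\ge3$ and let $0<\eps\le1/2$.
\begin{enumerate}
\item Every set of $n$ sites in $\IR^D$ has an $\eps$-Voronoi cover of size
\[
 O\bigl(n\,\eps^{-\beta_D}\log^{2D+1}(1/\eps)\bigr).
\]
For $D=3$ the size is $O(n\,\eps^{-1/2}\log^3(1/\eps))$.
\item There is a constant $C_D$ such that, for every $n\ge C_D\eps^{-k/2}$, some set of $n$ sites in $\IR^D$ has only $\eps$-Voronoi covers of size $\Omega(n\,\eps^{-\gamma_D})$.
\end{enumerate}
Since $\beta_3=\gamma_3=1/2$, the worst-case size in $\IR^3$ is $n/\sqrt\eps$ up to a factor $O(\log^3(1/\eps))$. As $D$ grows, the optimal exponent is $D/2-\Theta(\sqrt D)$.
\end{theorem}

The cover can also be searched quickly.

\begin{theorem}\label{thm:algorithmic}
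Fix $D\ge3$ and let $0<\eps\le1/2$. For every set of $n$ sites in $\IR^D$ there is a deterministic real-RAM data structure that returns an $\eps$-nearest neighbor of any query in time $O(\log(n/\eps))$. Its storage satisfies the bounds of Theorem~\ref{thm:main}(1).
\end{theorem}

For $D=3,4,5,6$, the exponents $3/2,\,2,\,5/2,\,3$ of~\cite{AFM17} become $1/2,\,3/4,\,4/3,\,5/3$. Our upper and lower exponents do not match for $D\ge4$. The lower bound concerns covers and not arbitrary data structures, and we do not analyze preprocessing time.

\paragraph{Our approach.}
We first treat queries in a ball that is well separated from the sites. Near each query there is a natural convex cell on which one site has error at most $\delta$. The number of cells needed is an integral $I(\delta)$, which we express through the Jacobian of a smoothed nearest-site map $g$.

The structure theorem bounds this integral by $O(\delta^{-(D-1)/2}\log(1/\delta))$. We measure how far the segment from the nearest site to a query can be extended before another site takes over. Only a small volume of queries has a short extension. For the other queries, $g$ takes values close to the boundary of a union of empty balls. That boundary is the zero set of an upper envelope, and it meets each ray from the origin once. The Cauchy--Schwarz inequality combines these two facts.

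For the upper bound, we compare this estimate with two others that depend on the number $t$ of sites. The result is linear in $t$, so it can be summed over a standard decomposition of an arbitrary input into separated instances. For the lower bound, we place grids on about $\sqrt D$ mutually orthogonal skew flats. Every choice of one site from each grid is tied at some query, and one cell can serve only a bounded number of these queries.

\paragraph{Relation to previous work.}
The structure theorem follows an idea of Park~\cite{Park26}. To construct optimal farthest-point coresets in hyperbolic space, Park extends the geodesic from a farthest point through the query and reduces the problem to an envelope on the $(D-1)$-dimensional ideal boundary. A lifted problem in $\IR^{D+1}$ thereby loses one dimension. That argument counts input points. We must count cells, and most cells may lie where several sites are nearly tied and the ray can hardly be extended. Lemmas~\ref{lem:slack} and~\ref{lem:envelope} are the quantitative replacements for the extension and the envelope.

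The closest algorithmic work is~\cite{AFM17}. Our search hierarchy is a version of its hierarchy of Macbeath regions, in the Delone-set form of Abdelkader and Mount~\cite{AbM18}. The decomposition into separated instances follows~\cite{AMM09}, where it was already shown that $O(\eps^{-(D-1)/2})$ candidate sites suffice for each instance. We reprove the forms we need. Our contribution is the count of the cells. Using Clarkson's exact structure~\cite{Cla88} on small instances and~\cite{AFM17} on large ones would give an exponent just above $\frac D2(1-1/\lceil D/2\rceil)$, which is at least $D/2-1$. Theorem~\ref{thm:algorithmic} improves on this combination as well, in every dimension $D\ge3$.

Several tools are borrowed. The smoothing is the logarithmic Laplace transform used by Klartag~\cite{Kla06} and by Bubeck and Eldan~\cite{BE15}. Adding a point to its normal is Dudley's device~\cite{Dud74}, and balancing primal against dual volume appears in~\cite{AFM12}. Lemma~\ref{lem:few} is a relative of the flag estimates of Vernicos and Walsh~\cite{VW21}. The lower-bound instance extends the classical two skew lines, whose exact Voronoi diagram has quadratic size; see~\cite{Eri03}.

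Section~\ref{sec:prelim} sets up the local problem, and Section~\ref{sec:structure} proves the structure theorem. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two parts of Theorem~\ref{thm:main}. Section~\ref{sec:algorithm} gives the data structure, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ depending only on $D$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Throughout, $0<\delta\le1/2$ and $L=\log(1/\delta)$.

\subsection{Standard tools}

A \emph{dyadic cube} is a set $\ell(z+[0,1)^D)$ with $z\in\mathbb Z^D$ and $\ell$ an integer power of two. A finite family of dyadic cubes divides $\IR^D$ into \emph{regions}: two points are in the same region if they belong to the same cubes of the family. We use three known results, for fixed $D$.

\begin{description}
\item[(T1)] After a similarity is applied to $P$, there is a family of $O(n)$ dyadic cubes such that each region has a site $p$ with $|q-p|\le2d_P(q)$ for all $q$ in the region~\cite{AM02}.
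\item[(T2)] The regions of a family of $N$ dyadic cubes can be cut into $O(N)$ axis-parallel boxes in total, some possibly unbounded. The region containing a query can be found in time $O(\log N)$ with storage $O(N)$~\cite[Chapter~2]{HP11}.
\item[(T3)] The boundary of a polytope in $\IR^{D+1}$ with $N$ facets has a triangulation with $O(N^{\lceil D/2\rceil})$ simplices~\cite{McM70,Cla88}.
\end{description}

\subsection{Separated instances and local norms}

A \emph{separated instance} is a nonempty finite set $S_0$ of sites with $6\le|p|\le32$. Let $S$ consist of $S_0$ and the vertices of the cube $Y=[-64,64]^D$, and put $t=|S|\lesssim|S_0|$. Let $p(x)$ be a nearest site of $S$ to $x$, with ties broken in a fixed order, and let $\rho(x)=|x-p(x)|$. Let $B$ be the ball of radius $2$ about the origin. For $x\in B$, we have $p(x)\in S_0$ and $4\le\rho(x)\le34$.

For $x\in\IR^D$ and $y\in Y$, define
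\[
 f(x)=\max_{p\in S}\Bigl(\ip xp-\frac{|p|^2}2\Bigr)=\frac{|x|^2-\rho(x)^2}2,
 \qquad
 \varphi(y)=\min_\lambda\sum_{p\in S}\lambda_p\frac{|p|^2}2 .
\]
The minimum is over probability vectors $\lambda$ with $\sum\lambda_pp=y$. We call a minimizer \emph{optimal for $y$}. The function $\varphi$ is convex, and an optimal $\lambda$ satisfies
\begin{equation}\label{eq:variance}
 \varphi(y)-\frac{|y|^2}2=\frac12\sum_p\lambda_p|p-y|^2\ge0 .
\end{equation}
In particular, $\varphi(p)=|p|^2/2$ at every site. The \emph{excess} of $y$ at $x$ is
\[
 e_x(y)=f(x)+\varphi(y)-\ip xy .
\]
For a site, $e_x(p)=(|x-p|^2-\rho(x)^2)/2$. In general $e_x(y)=\sum\lambda_pe_x(p)\ge0$, where $\lambda$ is optimal for $y$. Directly from the definition, if $e_x(p)=0$, then
\begin{equation}\label{eq:shift}
 e_{x+u}(y)=e_x(y)-\ip u{y-p}+e_{x+u}(p).
\end{equation}

Put $K_\delta(x)=\{y\in Y:e_x(y)\le\delta\}$. Since $e_x$ is convex and vanishes at $p(x)$,
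\begin{equation}\label{eq:dilate}
 K_{a\delta}(x)-p(x)\subseteq a\bigl(K_\delta(x)-p(x)\bigr)\qquad(a\ge1).
\end{equation}
The \emph{local norm} at $x$ is the scaled width of this convex body,
\[
 \|u\|_{x,\delta}=\frac1\delta\max_{y,y'\in K_\delta(x)}\ip u{y-y'} .
\]
For $x\in B$ we have $e_x\lesssim1$ on $Y$. By~\eqref{eq:dilate}, $K_\delta(x)$ then contains a homothet of $Y$ with ratio at least a constant times $\delta$. Together with $K_\delta(x)\subseteq Y$, this gives
\begin{equation}\label{eq:norm-range}
 |u|\lesssim\|u\|_{x,\delta}\lesssim|u|/\delta\qquad(x\in B).
\end{equation}
Equation~\eqref{eq:dilate} also gives, for every $x$,
\begin{equation}\label{eq:halving}
 \|u\|_{x,\delta}\le\|u\|_{x,\delta/2}\le2\|u\|_{x,\delta}.
\end{equation}

\begin{lemma}[Slow variation]\label{lem:slow}
If $\|x'-x\|_{x,\delta}\le1/2$, then $|x'-p(x)|^2\le\rho(x')^2+\delta$, and the norms $\|\cdot\|_{x,\delta}$ and $\|\cdot\|_{x',\delta}$ differ by a factor of at most $2$.
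\end{lemma}

\begin{proof}
Put $u=x'-x$ and $p=p(x)$. By~\eqref{eq:dilate},
\[
 |\ip u{y-p}|\le\tfrac12\max\{\delta,e_x(y)\}\qquad(y\in Y).
\]
Hence $e_x(y)-\ip u{y-p}\ge-\delta/2$ on $Y$. Taking $y=p(x')$ in~\eqref{eq:shift} gives $e_{x'}(p)\le\delta/2$, which is the first claim.

By~\eqref{eq:shift} again, $e_x(y)\le\delta$ implies $e_{x'}(y)\le2\delta$, and $e_x(y)>2\delta$ implies $e_{x'}(y)>\delta$. Thus $K_\delta(x)\subseteq K_{2\delta}(x')$ and $K_\delta(x')\subseteq K_{2\delta}(x)$. The second claim now follows from~\eqref{eq:dilate}.
\end{proof}

Let $\nu_\delta(x)$ be the volume of the unit ball of $\|\cdot\|_{x,\delta}$. The quantity that will count cells is
\[
 I(\delta)=\int_B\frac{dx}{\nu_\delta(x)} .
\]

\subsection{A smoothed nearest-site map}

Fix $\delta$. Let $\mu_x$ be the probability measure on $Y$ with density proportional to $\exp(-e_x(y)/\delta)$. Let $g(x)$ be its mean and $\Gamma(x)$ its covariance matrix, and put $H(x)=\Gamma(x)/\delta$.

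\begin{lemma}[Smoothing]\label{lem:smooth}
The maps $g$ and $x\mapsto x+g(x)$ are smooth and injective, and the derivative of $g$ is $H$. For all $x$ and $u$,
\begin{equation}\label{eq:smooth}
 e_x(g(x))\lesssim\delta,\qquad \bigl(u^{\mathsf T}\Gamma(x)u\bigr)^{1/2}\asymp\delta\|u\|_{x,\delta}.
\end{equation}
Consequently,
\begin{equation}\label{eq:density}
 1/\nu_\delta(x)\asymp\delta^{-D}\sqrt{\det\Gamma(x)}=\delta^{-D/2}\sqrt{\det H(x)} .
\end{equation}
\end{lemma}

\begin{proof}
The smooth function
\[
 x\longmapsto\delta\log\int_Y\exp\bigl((\ip xy-\varphi(y))/\delta\bigr)\,dy
\]
has gradient $g$ and positive definite Hessian $H$. This proves the first sentence.

Write $K=K_\delta(x)$. By~\eqref{eq:dilate}, $\vol K_{j\delta}(x)\le j^D\vol K$ for integers $j\ge1$. Hence $\int_Y\exp(-e_x/\delta)\asymp\vol K$, and
\[
 \mu_x\{j\delta\le e_x<(j+1)\delta\}\lesssim(j+1)^D\exp(-j)\qquad(j\ge0).
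\]
Summing over $j$ shows that $e_x$ has mean $O(\delta)$. Jensen's inequality then gives $e_x(g(x))\lesssim\delta$.

On the $j$th of these sets, $|\ip u{y-p(x)}|\le(j+1)\delta\|u\|_{x,\delta}$ by~\eqref{eq:dilate}. Summing again gives the upper bound on the variance of $\ip uy$. For the lower bound, shrink $K$ by the factor $1/4$ toward a point maximizing $\ip uy$, and also toward a point minimizing it. Both copies lie in $K$ and have $\mu_x$-measure bounded below by a constant. The values of $\ip uy$ on them differ by at least $\delta\|u\|_{x,\delta}/2$. This proves~\eqref{eq:smooth}, and~\eqref{eq:density} follows by comparing unit balls.
\end{proof}

\section{The Structure Theorem}\label{sec:structure}

Since $g$ is injective with bounded image, $\int_B\det H\lesssim1$. With~\eqref{eq:density} and Cauchy--Schwarz, this gives the familiar bound $I(\delta)\lesssim\delta^{-D/2}$. This section gains a factor of nearly $\sqrt\delta$ by locating the image of $g$ near a hypersurface.

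\subsection{Moving queries along rays}

Define the \emph{slack} of $x\in B$ by
\[
 \sigma(x)=\min_{p\in S\setminus\{p(x)\}}\frac{2e_x(p)}{|p-p(x)|^2}.
\]
For $0<s<1$, the inequality $\sigma(x)\ge s$ says that the segment from $p(x)$ to $x$ can be stretched by the factor $1/(1-s)$ without leaving the Voronoi cell of $p(x)$. Put
\[
 \theta(x)=\delta+\min\{1,\delta/\sigma(x)\},
\]
where the minimum is $1$ if $\sigma(x)=0$.

\begin{lemma}[Few queries have small slack]\label{lem:slack}
For every $s>0$, we have $\vol\{x\in B:\sigma(x)<s\}\lesssim s$. Consequently, $\int_B\theta\lesssim\delta L$.
\end{lemma}

\begin{proof}
We may assume $s<1/34$. Let $B'$ be the ball of radius $2-34s$ about the origin. For $z\in B'$, put
\[
 \Phi(z)=(1-s)z+s\,p(z).
\]
Since $\rho(z)\le34$, we have $\Phi(z)\in B$.

Let $p_0=p(z)$ and let $p\ne p_0$ be another site. The function $x\mapsto|x-p|^2-|x-p_0|^2$ is affine. It is nonnegative at $z$ and equals $|p-p_0|^2$ at $p_0$, so it is at least $s|p-p_0|^2$ at $\Phi(z)$. Thus $p_0$ is the unique nearest site of $\Phi(z)$, and $\sigma(\Phi(z))\ge s$.

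It follows that $\Phi$ is injective. On each Voronoi cell it is a homothety with ratio $1-s$. Therefore
\[
 \vol\{x\in B:\sigma(x)\ge s\}\ge(1-s)^D\vol B'\ge\vol B-O(s),
\]
which is the first claim. For the second,
\[
 \int_B\min\{1,\delta/\sigma\}=\int_0^1\vol\{x\in B:\sigma(x)<\delta/a\}\,da
 \lesssim\int_0^1\min\{1,\delta/a\}\,da\lesssim\delta L .\qedhere
\]
\end{proof}

\subsection{The boundary envelope}

Each $z\in B$ is the center of an open ball of radius $\rho(z)$ that contains no site. Define the \emph{boundary envelope} of these balls by
\begin{equation}\label{eq:envelope}
 \psi(y)=\max_{z\in B}\frac{\rho(z)^2-|y-z|^2}{2}
 =\max_{z\in B}\bigl(\ip zy-f(z)\bigr)-\frac{|y|^2}2 .
\end{equation}
It is positive exactly on their union.

\begin{lemma}[Envelope estimates]\label{lem:envelope}
For every $x\in B$, we have $|\psi(g(x))|\lesssim\theta(x)$. Moreover,
\[
 \int_Y\frac{dy}{\delta+|\psi(y)|}\lesssim L .
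\]
\end{lemma}

\begin{proof}
Put $y=g(x)$. By the definition of the excess,
\[
 \psi(y)=\varphi(y)-\frac{|y|^2}2-\min_{z\in B}e_z(y).
\]
The last minimum lies between $0$ and $e_x(y)$, and $e_x(y)\lesssim\delta$ by~\eqref{eq:smooth}. Let $\lambda$ be optimal for $y$. The mean minimizes the average squared distance, so~\eqref{eq:variance} gives, when $\sigma(x)>0$,
\[
 0\le\varphi(y)-\frac{|y|^2}2\le\frac12\sum_p\lambda_p|p-p(x)|^2
 \le\frac{\sum_p\lambda_pe_x(p)}{\sigma(x)}=\frac{e_x(y)}{\sigma(x)}\lesssim\frac\delta{\sigma(x)} .
\]
The same difference is always $O(1)$. This proves the first claim.

For $|y|\le3$, taking $z=0$ in~\eqref{eq:envelope} gives $\psi(y)>1$. Now fix a unit vector $\xi$. For $z\in B$, the function $r\mapsto r\ip z\xi-f(z)-r^2/2$ has derivative at most $2-r$, which is at most $-1$ when $r\ge3$. Hence $\psi(r\xi)$ decreases at rate at least one on $[3,\infty)$. On this half-line, the set where $|\psi(r\xi)|\le a$ therefore has length at most $2a$. So the integral of $1/(\delta+|\psi|)$ along the part of the ray in $Y$ is $O(L)$. Integration in polar coordinates finishes the proof.
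\end{proof}

\subsection{The dimension drop}

\begin{theorem}[Boundary bound]\label{thm:structure}
Every separated instance satisfies $I(\delta)\lesssim\delta^{-(D-1)/2}L$, whatever its number of sites.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:envelope} and the substitution $y=g(x)$,
\[
 \int_B\frac{\det H}{\theta}\lesssim\int_B\frac{\det H(x)\,dx}{\delta+|\psi(g(x))|}
 \le\int_Y\frac{dy}{\delta+|\psi(y)|}\lesssim L .
\]
Equation~\eqref{eq:density}, Cauchy--Schwarz, and Lemma~\ref{lem:slack} now give
\[
 I(\delta)\lesssim\delta^{-D/2}\Bigl(\int_B\theta\Bigr)^{1/2}\Bigl(\int_B\frac{\det H}{\theta}\Bigr)^{1/2}
 \lesssim\delta^{-D/2}(\delta L)^{1/2}L^{1/2}.\qedhere
\]
\end{proof}

\section{The Upper Bound}\label{sec:upper}

We first bound $I(\delta)$ by a quantity linear in the number of sites. We then turn this into a cover of a separated instance, and finally assemble a cover of an arbitrary input.

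\subsection{Instances with few sites}

\begin{lemma}[Combinatorial bound]\label{lem:few}
Every separated instance satisfies $I(\delta)\lesssim t^{\lceil D/2\rceil}L^D$.
\end{lemma}

\begin{proof}
Apply (T3) to the epigraph of $f$ over $[-2,2]^D$, truncated from above. Projecting its lower boundary divides this cube into $O(t^{\lceil D/2\rceil})$ simplices, each inside one Voronoi cell. It suffices to show that each simplex $\Delta$ contributes $O(L^D)$ to $I(\delta)$.

Let $\Delta$ lie in the cell of $p$, and let $x\in\Delta\cap B$. If $x\pm u\in\Delta$, then~\eqref{eq:shift} gives
\[
 0\le e_{x\pm u}(y)=e_x(y)\mp\ip u{y-p}.
\]
Thus $|\ip u{y-p}|\le\delta$ on $K_\delta(x)$, and $\|u\|_{x,\delta}\le2$.

Let $z_0,\dots,z_D$ be the vertices of $\Delta$ and $a_0,\dots,a_D$ the barycentric coordinates of $x$. By symmetry, we need only integrate over the part where $a_0$ is largest. There we may take $u=a_i(z_i-z_0)$ for each $i\ge1$. Combining this with~\eqref{eq:norm-range} gives $\|z_i-z_0\|_{x,\delta}\lesssim1/(a_i+\delta)$. Hence
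\[
 \nu_\delta(x)\gtrsim\vol(\Delta)\prod_{i=1}^D(a_i+\delta).
\]
The contribution of this part is at most a constant times $\bigl(\int_0^1da/(a+\delta)\bigr)^D\lesssim L^D$.
\end{proof}

\subsection{Counting by shape}

Let $b_1(x)\ge\dots\ge b_D(x)$ be the square roots of the eigenvalues of $\Gamma(x)$. By~\eqref{eq:norm-range} and~\eqref{eq:smooth}, $\delta\lesssim b_i(x)\lesssim1$ on $B$. Rounding these numbers down to powers of two divides $B$ into $O(L^D)$ measurable \emph{shape classes}. For a class $A$, write $b_1\ge\dots\ge b_D$ for the rounded values, and put $I_A=\int_Adx/\nu_\delta(x)$.

\begin{lemma}[Shape bounds]\label{lem:shape}
Every shape class $A$ satisfies
\begin{equation}\label{eq:shape1}
 I_A\lesssim\prod_{j=1}^D\min\{b_j/\delta,\ 1/b_j\}
\end{equation}
and, for each $1\le i\le D$,
\begin{equation}\label{eq:shape2}
 I_A\lesssim t^iL^{i-1}\prod_{j=i}^D\frac{b_i}{b_j}.
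\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:density}, $I_A\asymp\vol(A)\prod_j(b_j/\delta)$. The map $x\mapsto x+g(x)$ is injective and sends $B$ into a bounded set. Therefore
\[
 \vol(A)\prod_j\max\{1,b_j^2/\delta\}\le\int_A\det(\mathrm{Id}+H)\lesssim1,
\]
which proves~\eqref{eq:shape1}. Similarly, $\vol g(A)\asymp\vol(A)\prod_j(b_j^2/\delta)$, so
\begin{equation}\label{eq:dual-volume}
 I_A\asymp\frac{\vol g(A)}{b_1\cdots b_D}.
\end{equation}
It remains to cover $g(A)$ by a small number of small sets.

Fix $x\in A$, and write $K=K_\delta(x)$ and $p_0=p(x)$. For each site $p$, let $\tau_p$ be the largest number in $\{1,\frac12,\frac14,\dots\}$ with $\tau_pe_x(p)\le\delta$. Since $e_x\lesssim1$, there are $O(L)$ possible values of $\tau_p$. Put $W=\{\tau_p(p-p_0):p\in S\}$, a set containing $0$. We claim that
\begin{equation}\label{eq:generators}
 \conv W\subseteq K-p_0\subseteq3\conv W .
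\end{equation}
The first inclusion follows from the convexity of $e_x$. For the second, let $y\in K$ and let $\lambda$ be optimal for $y$. Then
\[
 y-p_0=\sum_p\frac{\lambda_p}{\tau_p}\,\tau_p(p-p_0),
 \qquad
 \sum_p\frac{\lambda_p}{\tau_p}\le\sum_p\lambda_p\Bigl(1+\frac{2e_x(p)}\delta\Bigr)\le3 .
\]

Choose $w_1,\dots,w_D\in W$ successively, each as far as possible from the linear span of the earlier ones. Let $h_1\ge\dots\ge h_D>0$ be these distances, and let $\xi_1,\dots,\xi_D$ be the resulting Gram--Schmidt basis. The greedy choice puts $W$ inside the box
\[
 R=\{v:|\ip v{\xi_j}|\le h_j\text{ for all }j\}.
\]
In the coordinates $\ip v{\xi_j}/h_j$, the vectors $w_1,\dots,w_D$ form a triangular matrix with unit diagonal and entries of absolute value at most one. Its inverse is bounded in terms of $D$. Thus $\conv\{\pm w_1,\dots,\pm w_D\}$ contains a constant multiple of $R$.

By~\eqref{eq:generators}, $K$ and $R$ now have comparable widths in every direction. Equation~\eqref{eq:smooth} gives $u^{\mathsf T}\Gamma(x)u\asymp\sum_jh_j^2\ip u{\xi_j}^2$. The min--max principle then yields $h_j\asymp b_j$ for all $j$.

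Since $e_x(g(x))\lesssim\delta$, equations~\eqref{eq:dilate} and~\eqref{eq:generators} place $g(x)-p_0$ in a constant multiple of $R$. So its coordinate along $\xi_j$ is $O(b_j)$ for $j<i$, and its distance from the span of $w_1,\dots,w_{i-1}$ is $O(b_i)$. These conditions confine $g(x)$ to a set of volume $O(b_1\cdots b_{i-1}b_i^{D-i+1})$. For the given class, this set depends only on $p_0,w_1,\dots,w_{i-1}$, for which there are $O(t(tL)^{i-1})$ choices. Substitution in~\eqref{eq:dual-volume} proves~\eqref{eq:shape2}.
\end{proof}

The first bound is small unless almost all the $b_j$ are near $\sqrt\delta$. The second says that such nearly round shapes require many sites. We now balance the two.

\begin{theorem}[Cost per site]\label{thm:per-site}
Every separated instance satisfies $I(\delta)\lesssim t\,\delta^{-\beta_D}L^{2D}$. If $D=3$, then $I(\delta)\lesssim t\,\delta^{-1/2}L^2$.
\end{theorem}

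\begin{proof}
Let $h=\lceil D/2\rceil$. Take the geometric mean of Theorem~\ref{thm:structure} and Lemma~\ref{lem:few}, with weights $1-1/h$ and $1/h$. This gives
\[
 I(\delta)\lesssim t\,\delta^{-\frac{D-1}2(1-1/h)}L^{1+(D-1)/h}.
\]
It proves the claim for $D=3$, and it accounts for the first term in the definition of $\beta_D$.

For the second term, fix a shape class. Write $t=\delta^{-\kappa}$ with $\kappa>0$, and $b_j=\delta^{1/2-u_j}$. Let $u_j^+$ and $u_j^-$ be the positive and negative parts of $u_j$, and put
\[
 U_+=\sum_ju_j^+,\qquad U_-=\sum_ju_j^-,\qquad T=U_++U_-+\kappa,\qquad\omega=\sqrt{D/2}.
\]
The product in~\eqref{eq:shape1} equals $\delta^{-D/2+U_++U_-}$. The product in~\eqref{eq:shape2} equals $\delta^{-\sum_{j\ge i}(u_i-u_j)}$, and $\sum_{j\ge i}(u_i-u_j)\le Du_i^++U_-$. Hence $I_A\lesssim t\,\delta^{-E}L^D$, where
\[
 E=\min\Bigl\{\omega^2-T,\ \min_{1\le i\le D}\bigl((i-1)\kappa+Du_i^++U_-\bigr)\Bigr\}.
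\]

We claim that $E\le cT$ for $c=\max\{2,\omega\}$. Put $a=E-U_-$. The claim is clear if $a\le0$, so assume $a>0$. For each $i$, we have $Du_i^+\ge(a-(i-1)\kappa)^+$. Summing over $i$ gives
\[
 DU_+\ge\int_0^D(a-\kappa s)^+\,ds .
\]
If $a\le D\kappa$, the integral is $a^2/(2\kappa)$, so $a\le\sqrt{2D\kappa U_+}\le\omega(\kappa+U_+)$. Otherwise, the integral is at least $Da/2$, so $a\le2U_+$. In both cases $E=a+U_-\le cT$.

Together with $E\le\omega^2-T$, this gives $E\le c\omega^2/(c+1)$. If $\omega\ge2$, the right side is $\omega^2-\omega+\omega/(\omega+1)$. If $\omega\le2$, it is $2\omega^2/3$. Each is at most $\omega^2-\omega+1=D/2-\sqrt{D/2}+1$. Summing over the $O(L^D)$ classes completes the proof.
\end{proof}

\subsection{Covering a separated instance}

Write $N_{x,\delta}(\eta)=\{x':\|x'-x\|_{x,\delta}\le\eta\}$. By~\eqref{eq:norm-range}, we can fix a constant $0<\eta\le1/(10D)$ such that $N_{x,\delta}(\eta)\subseteq B$ whenever $|x|\le1$. Let $X_\delta$ be a maximal subset of the closed unit ball for which the sets $N_{x,\delta}(\eta)$ are pairwise disjoint.

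Every $D$-dimensional normed space has an Auerbach basis, that is, a basis of unit vectors whose coordinate functionals have norm one. For $x\in X_\delta$, take such a basis for $\|\cdot\|_{x,\delta}$. Let $\Pi_{x,\delta}$ be the parallelotope of points $q$ for which all coordinates of $q-x$ have absolute value at most $1/(2D)$. Then
\[
 N_{x,\delta}\bigl(1/(2D)\bigr)\subseteq\Pi_{x,\delta}\subseteq N_{x,\delta}(1/2).
\]

\begin{lemma}[Local cover]\label{lem:local-cover}
We have $|X_\delta|\lesssim I(\delta)$. The parallelotopes $\Pi_{x,\delta}$, for $x\in X_\delta$, cover the unit ball. If $q\in\Pi_{x,\delta}$ and $|q|\le1$, then $|q-p(x)|\le\rho(q)+\delta/8$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:slow}, $\nu_\delta\asymp\nu_\delta(x)$ on $N_{x,\delta}(\eta)$. Each of these disjoint subsets of $B$ therefore contributes at least a positive constant to $I(\delta)$.

Let $|q|\le1$. By maximality, $N_{q,\delta}(\eta)$ meets $N_{x,\delta}(\eta)$ for some $x\in X_\delta$. The norms at $q$ and at $x$ are both within a factor $2$ of the norm at a common point. Hence $\|q-x\|_{x,\delta}\le4\eta+\eta\le1/(2D)$, and $q\in\Pi_{x,\delta}$.

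Finally, Lemma~\ref{lem:slow} gives $|q-p(x)|^2\le\rho(q)^2+\delta$ on $\Pi_{x,\delta}$. The last claim follows because $\rho(q)\ge4$.
\end{proof}

\subsection{The global construction}

Normalize $P$ as in (T1). For a power of two $\ell$, let $r_\ell=\sqrt D\,\ell$ be the diameter of a dyadic cube of side $\ell$. Order $P$ so that each site after the first is as far as possible from the set of earlier sites. Let $P_\ell$ be the shortest prefix such that every site is within distance $\eps r_\ell$ of it. These sets are nested, and distinct points of $P_\ell$ are more than $\eps r_\ell$ apart.

For a dyadic cube $Q$ with side $\ell$ and center $c$, put
\[
 S_Q=\{p\in P_\ell:|p-c|\le32r_\ell\}.
\]
Call $Q$ \emph{active} if $6r_\ell\le d_P(c)\le29r_\ell$ and $|S_Q|\ge2$. Moving $c$ to the origin and dividing by $r_\ell$ turns $S_Q$, for an active cube, into a separated instance. It also places $Q$ inside the unit ball.

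\begin{lemma}[Active cubes]\label{lem:active}
The following statements hold.
\begin{enumerate}
\item The sum of $|S_Q|$ over all active cubes is $O(n\log(1/\eps))$.
\item If $q$ lies in an active cube $Q$ of side $\ell$, then $d_P(q)\ge5r_\ell$ and $d_{S_Q}(q)\le d_P(q)+\eps r_\ell$.
\item If $q$ lies in no active cube, every site $p$ with $|q-p|\le2d_P(q)$ is an $\eps$-nearest neighbor of $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $P'_\ell$ consist of the points of $P_\ell$ that have another point of $P_\ell$ within distance $64r_\ell$. Active cubes of side $\ell$ use only points of $P'_\ell$, and each point is used by $O(1)$ of them.

Let $j=\lceil\log_2(128/\eps)\rceil$. Points of $P_{2^j\ell}$ are more than $128r_\ell$ apart. Thus each point of $P'_\ell\cap P_{2^j\ell}$ has a neighbor in $P_\ell\setminus P_{2^j\ell}$ within distance $64r_\ell$, and distinct points have distinct such neighbors. It follows that $|P'_\ell|\le2|P_\ell\setminus P_{2^j\ell}|$. A site lies in this difference for at most $j$ values of $\ell$, so $\sum_\ell|P'_\ell|\le2jn$.

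For (2), we have $|q-c|\le r_\ell/2$, which gives the first inequality. A nearest site of $q$ is within $30r_\ell$ of $c$. Some point of $P_\ell$ is within $\eps r_\ell$ of that site, and it belongs to $S_Q$.

For (3), we may assume $q\notin P$. Choose $\ell$ with $14r_\ell\le|q-p|<28r_\ell$, and let $Q$ be the dyadic cube of side $\ell$ containing $q$. Then $7r_\ell\le d_P(q)<28r_\ell$, so its center satisfies $6r_\ell\le d_P(c)\le29r_\ell$. Since $Q$ is not active, $|S_Q|\le1$. Both $p$ and a nearest site of $q$ lie within $\eps r_\ell$ of a point of $S_Q$, and this must be the same point. Therefore $|q-p|\le d_P(q)+2\eps r_\ell\le(1+\eps)d_P(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $\delta_*$ be the power of two in $(\eps/2,\eps]$. For each active cube $Q$, apply Lemma~\ref{lem:local-cover} with $\delta=\delta_*$ to its separated instance. Return to the original coordinates, and intersect each parallelotope with the closure of $Q$. The resulting cells have at most $4D$ facets. If $Q$ has side $\ell$, then for a point $q\in Q$ in a cell with site $p$, Lemma~\ref{lem:active}(2) gives
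\[
 |q-p|\le d_P(q)+\eps r_\ell+\eps r_\ell/8\le(1+\eps)d_P(q).
\]
The same inequality between the outer terms holds on the boundary of $Q$, where Lemma~\ref{lem:active}(2) extends by continuity. By Theorem~\ref{thm:per-site} and Lemma~\ref{lem:active}(1), the total number of these cells satisfies the stated bounds.

Now apply (T2) to the active cubes together with the cubes of (T1). This gives $O(n\log(1/\eps))$ boxes. Each box is either contained in an active cube or disjoint from all of them. To each box of the second kind, assign the site supplied by (T1). This site is valid by Lemma~\ref{lem:active}(3), and it remains valid on the closure of the box. Adding these closed boxes completes the cover.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

The hard input has many points at which several sites are exactly tied. We charge each such point to a vertex of a cell that contains it.

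\subsection{Grids on skew flats}

Let $m$ and $k$ be as in the introduction. Since $mk\ge D+1-m$, we can choose integers $0\le k_1,\dots,k_m\le k$ with sum $D+1-m$. Write
\[
 x=(x_0,x_1,\dots,x_m)\in\IR^{m-1}\times\IR^{k_1}\times\dots\times\IR^{k_m}=\IR^D .
\]
Let $c_1,\dots,c_m\in\IR^{m-1}$ be unit vectors forming a regular simplex. Put $M=\lceil\eps^{-1/2}\rceil$ and $G_i=\{0,1/M,\dots,1\}^{k_i}$.

For $y\in G_i$, let $p_i(y)$ be the point with $x_0=c_i$, $x_i=y$, and all other blocks zero. Let $P_0$ be the set of all these points. Then $|P_0|\le m(M+1)^k$, and
\begin{equation}\label{eq:skew}
 |x-p_i(y)|^2=|x|^2+1-2\ip{x_0}{c_i}-|x_i|^2+|x_i-y|^2 .
\end{equation}
A \emph{tuple} is an element $\mathbf y=(y_1,\dots,y_m)$ of $G_1\times\dots\times G_m$. There are $(M+1)^{D+1-m}$ tuples.

\begin{lemma}[Exact and approximate ties]\label{lem:ties}
There is a closed cube $Z$, depending only on $D$, with the following properties.
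\begin{enumerate}
\item For each tuple $\mathbf y$, there is a point $x^{\mathbf y}\in Z$ for which all of $p_1(y_1),\dots,p_m(y_m)$ are nearest sites in $P_0$.
\item For each constant $C$ and each point $z$, only $O_C(1)$ tuples satisfy
\[
 |z-p_i(y_i)|^2\le d_{P_0}(z)^2+C\eps\qquad\text{for all }i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $x_i=y_i$ for $i\ge1$. Choose $x_0$ so that $2\ip{x_0}{c_i}+|y_i|^2$ is independent of $i$. The vectors $c_i$ are affinely independent, so this linear system has a unique solution, bounded in terms of $D$. Equation~\eqref{eq:skew} gives the claim.

For (2), equation~\eqref{eq:skew} implies $|z_i-y_i|^2\le\min_{y\in G_i}|z_i-y|^2+C\eps$. Squared distance to a grid separates into coordinates, so the same inequality holds in each coordinate. In one coordinate, moving $j$ grid steps away from a nearest grid point increases the squared distance by at least $j(j-1)/M^2$. Since $\eps M^2\le4$, each coordinate has $O_C(1)$ possible values.
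\end{proof}

\subsection{The hard instance}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Choose $C_D$ so that $n\ge m(M+1)^k$. Form $P$ from $\lfloor n/|P_0|\rfloor$ translated copies of $P_0$, adding further sites to reach $n$. Place the copies and the further sites far apart, so that every $\eps$-nearest neighbor of a point in a copy's cube $Z$ belongs to that copy. A cell of a cover has only one site, so it meets at most one of these cubes.

Fix a copy and a tuple $\mathbf y$. Let $\mathcal C$ be a cell containing $x^{\mathbf y}$, and let $v$ be its site. The function
\[
 x\longmapsto\frac1m\sum_{i=1}^m|x-p_i(y_i)|^2-|x-v|^2
\]
is affine and nonpositive at $x^{\mathbf y}$. Hence it is nonpositive at some vertex $z$ of the polytope $\mathcal C\cap Z$. At this vertex,
\[
 \frac1m\sum_{i=1}^m|z-p_i(y_i)|^2\le|z-v|^2\le(1+\eps)^2d_P(z)^2\le d_P(z)^2+O(\eps).
\]
Every term of the average is at least $d_P(z)^2$. Every term is therefore at most $d_P(z)^2+O(\eps)$. Charge $\mathbf y$ to the pair $(\mathcal C,z)$.

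By Lemma~\ref{lem:ties}(2), each pair is charged $O(1)$ times. The polytope $\mathcal C\cap Z$ has $O(1)$ vertices. Thus each copy requires $\Omega(M^{D+1-m})$ cells of its own. There are $\Omega(nM^{-k})$ copies, so the cover has $\Omega(nM^{D+1-m-k})=\Omega(n\eps^{-\gamma_D})$ cells.
\end{proof}

\begin{remark}
The proof uses only that the cells have a bounded number of facets. The lower bound therefore holds with any constant in place of $4D$, and it applies to subdivisions as well as to overlapping covers.
\end{remark}

\section{Algorithmic Construction}\label{sec:algorithm}

\subsection{The search hierarchy}

For each active cube, store the parallelotopes $\Pi_{x,\delta}$ of its separated instance at all levels $\delta=\frac12,\frac14,\dots,\delta_*$. At the last level, also store the sites $p(x)$. The \emph{children} of a parallelotope at level $\delta$ are the parallelotopes at level $\delta/2$ that intersect it.

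\begin{lemma}[Bounded branching]\label{lem:branching}
The first level has $O(1)$ parallelotopes, and every parallelotope has $O(1)$ children.
\end{lemma}

\begin{proof}
The first claim follows from $|X_{1/2}|\lesssim I(1/2)$ and~\eqref{eq:norm-range}. For the second, let $z\in\Pi_{x,\delta}\cap\Pi_{x',\delta/2}$. Lemma~\ref{lem:slow} and~\eqref{eq:halving} give
\[
 \|\cdot\|_{x,\delta}\asymp\|\cdot\|_{z,\delta}\asymp\|\cdot\|_{z,\delta/2}\asymp\|\cdot\|_{x',\delta/2}.
\]
So $N_{x',\delta/2}(\eta)$ has volume comparable to $\nu_\delta(x)$ and lies in $N_{x,\delta}(C)$ for a constant $C$. These sets are disjoint for distinct children, and comparing volumes proves the claim.
\end{proof}

\begin{algorithm}[htbp]
\caption{Approximate nearest-neighbor query}\label{alg:query}
\begin{algorithmic}[1]
\State Locate $q$ among the active cubes and the cubes of (T1), using (T2)
\If{$q$ lies in no active cube}
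 \State \Return the site supplied by (T1)
\EndIf
\State Take the smallest active cube containing $q$, and normalize $q$ accordingly
\State Find a parallelotope at level $1/2$ containing $q$
\While{the current level exceeds $\delta_*$}
 \State Move to a child containing $q$
\EndWhile
\State \Return the site stored with the current parallelotope
\end{algorithmic}
\end{algorithm}

\subsection{Query time and storage}

\begin{proof}[Proof of Theorem~\ref{thm:algorithmic}]
Use Algorithm~\ref{alg:query}. Each region of (T2) stores its site from (T1) and, if there is one, the smallest active cube containing it. Every level of a hierarchy covers the unit ball, so a child containing $q$ always exists. The returned site is an $\eps$-nearest neighbor by the proof of Theorem~\ref{thm:main}(1).

There are $O(n\log(1/\eps))$ cubes, so locating $q$ takes time $O(\log(n/\eps))$. The hierarchy has $O(\log(1/\eps))$ levels. By Lemma~\ref{lem:branching}, each step of the descent tests $O(1)$ linear inequalities.

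Each parallelotope occupies $O(1)$ words, including its child pointers. The hierarchy of one cube therefore has size $O(\sum_\delta I(\delta))$. Since $\beta_D>0$, the sum of the bounds in Theorem~\ref{thm:per-site} over the levels is at most a constant times the bound for $\delta_*$. Lemma~\ref{lem:active}(1) now gives the stated storage.
\end{proof}

\begin{remark}[A space--time tradeoff]
Given $J\ge1$, build hierarchies only for the cubes with $|S_Q|>J$, and scan $S_Q$ for the others. There are $O(n\log(1/\eps)/J)$ hierarchies. By Theorem~\ref{thm:structure}, the query time is $O(\log(n/\eps)+J)$ and the storage is
\[
 O\Bigl(n\log\frac1\eps+\frac nJ\,\eps^{-(D-1)/2}\log^2\frac1\eps\Bigr).
\]
The corresponding tradeoff in~\cite{AFM17} has $\eps^{-D/2}$ in place of $\eps^{-(D-1)/2}$, apart from logarithmic factors.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

Approximate nearest neighbors in $\IR^D$ can be found in logarithmic time with polynomially less storage, as a function of $1/\eps$, than the lifting to a general convex function provides. In three dimensions, the worst-case size of an $\eps$-Voronoi cover is $n/\sqrt\eps$ up to logarithmic factors. The matching upper bound comes from the boundary envelope, which removes one dimension from each separated instance. In high dimensions, counting by shape shows that the optimal exponent lies between $D/2-\sqrt{D+1}$ and $D/2-\sqrt{D/2}+1$.

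The exact exponent remains open for $D\ge4$; for $D=4$ it lies between $1/2$ and $3/4$. It would also be useful to build the hierarchy in time close to its size. Finally, we do not know whether a data structure that is not based on a cover can beat the exponent $\gamma_D$ while keeping logarithmic query time.

\end{document}
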